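\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\F{\mathbf F}\def\D{\Delta}
\def\cP{\mathcal P}\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cQ{\mathcal Q}
\def\Sel{\mathrm{Sel}}\def\Cl{\mathrm{Cl}}

\title{Modular forms modulo $2$:\\ irregular prime determinants and twists by primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\D=\sum q^{(2m+1)^2}\in\F_2[[q]]$. Every exponent occurring in $\D^3$ is a prime times a square. Combining this fact with the nilpotence of the Hecke operators modulo $2$, we prove two existence theorems in which a single prime varies. First, the class group of binary quadratic forms of discriminant $-4p$ contains $(\Z/3\Z)^2$ for infinitely many primes $p$. Second, for $\ell=3$ and $\ell=5$, there are elliptic curves over $\Q$ having infinitely many quadratic twists by primes whose Tate--Shafarevich group contains an element of order $\ell$.
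\end{abstract}

\section{Introduction}

Let $\D\in\F_2[[q]]$ be the reduction of the discriminant form. Nicolas and Serre \cite{NS} determined the order of nilpotence of the Hecke operators on its odd powers. This order is $2$ for $\D^3$ and $\D^5$. Correspondingly, these two series detect primes; for instance
\begin{equation}\label{D3}
\D^3=\sum q^{pz^2}\qquad(p\equiv3\bmod 8\text{ prime},\ z\geq1\text{ odd},\ v_p(z)\text{ even}).
\end{equation}
We use such series to find numbers $pz^2$ among the values of $y^k-dt^2$, for arbitrarily large $k$. The square factor is harmless in questions that depend only on a quadratic field.

Write $C(\delta)$ for the group of classes of primitive positive binary forms of discriminant $\delta$. Gauss \cite[art.~306]{Ga} calls the determinant $-n$ \emph{irregular} when the principal genus of $C(-4n)$ is not cyclic. The prime $n=307$ is an example.

\begin{theorem}\label{thG}
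There are infinitely many irregular prime determinants. More precisely, $C(-4p)$ contains $(\Z/3\Z)^2$ for infinitely many primes $p\equiv3\pmod 8$.
\end{theorem}

Write $E_D$ for the quadratic twist of an elliptic curve $E$ by $D$.

\begin{theorem}\label{thS}
Let $\ell=3$ or $5$, and let $E/\Q$ be a semistable elliptic curve with a rational point $P$ of order $2\ell$. If $\ell=3$, assume that neither $E$ nor $E/\langle \ell P\rangle$ has all its $2$-torsion rational. Then there is an integer $d>0$ such that, for infinitely many primes $p$, the curve $E_{-dp}$ has rank $0$ and $\Sha(E_{-dp})$ has an element of order $\ell$.
\end{theorem}

This applies with $\ell=5$ to the curve $y^2+xy=x^3-45x+81$, of conductor $66$. The same method shows that $y^2=x^3-p^3$ has $\Sha[3]\neq0$ for infinitely many primes $p$ (\S\ref{ex}).

The use of $y^k-t^2$ to produce ideal classes of order $k$ goes back to Nagell \cite{Na}. Sieve and circle methods give divisibility of class numbers for discriminants with a bounded number of prime factors; see Belabas--Fouvry \cite{BF} and, for two prime factors, Byeon--Lee \cite{BL}. The passage from ideal classes to Selmer groups is due to Frey \cite{Fr}. The closest antecedent of Theorem~\ref{thS} is the work of Balog and Ono \cite{BO}, where the twisting integer has several variable prime factors. The idea of proving that an equation $n=dt^2+pz^2$ is soluble by showing that its number of solutions is odd was used by Bouniakowsky and Liouville. Here we exploit the $2$-adic continuity of this parity in the exponent $k$, when $n=y^k$ (Proposition~\ref{cont}).

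The method has limits. It gives no positive density and no control of $z$. It does not produce non-cyclic class groups for the maximal order of $\Q(\sqrt{-p})$. It also says nothing about the parity of the partition function, the best known application of \cite{NS}; for that problem see \cite{Wa}.

\section{Preliminaries}

\subsection{Forms supported on primes times squares}\label{det}

Let $M$ be a multiple of $8$ and let $\Omega$ be a coset of the squares in $(\Z/M\Z)^\times$. We call the set $\cP$ of primes lying in $\Omega$ a \emph{quadratic class} modulo $M$. We call it \emph{good} if $\Omega$ contains no square and some odd quadratic character $\chi$ modulo $M$ equals $1$ on $\Omega$.

Every quadratic class contains a good one. Indeed, take two primes $r\equiv 3\pmod 4$ and $r'$ not dividing $M$, and impose $(\frac pr)=1$ and $(\frac p{r'})=-1$.

For a good class, put
\[
S=\{pz^2:\ p\in\cP,\ (z,M)=1,\ v_p(z)\text{ even}\},\qquad
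g=\frac12\sum_{\substack{n\geq1\\ n\bmod M\in\Omega}}\Bigl(\sum_{\delta\mid n}\chi(\delta)\Bigr)q^n .
\]
The series $g$ is obtained by restricting an Eisenstein series to progressions, so it is a modular form of weight $1$ on some $\Gamma_1(L)$.

\begin{lemma}\label{lemg}
The coefficients of $g$ are integers, and $g\equiv\sum_{n\in S}q^n\pmod 2$.
\end{lemma}

\begin{proof}
The inner sum is multiplicative in $n$. A prime with even exponent contributes an odd factor. A prime with odd exponent contributes an even factor, and there is at least one such prime since $n$ is not a square. So the coefficient is an integer, and it is even unless there is exactly one such prime $p$. In that case $p\in\cP$, hence $\chi(p)=1$, and $p$ contributes $v_p(n)+1$. The coefficient is then odd if and only if $v_p(n)\equiv1\pmod4$.
\end{proof}

\noindent\emph{Example.} For $M=8$, $\Omega=\{3\}$ and $\chi=(\frac{-2}{\cdot})$, the coefficient of $q^n$ counts the representations $n=a^2+2b^2$ with $a,b$ odd and positive. Thus $g\equiv\D^3$, which gives (\ref{D3}).

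\subsection{Nilpotence and periodicity}

\begin{proposition}\label{per}
For each odd $N$ there is an odd integer $e$ with the following property. Let $f=\sum a(n)q^n\in\Z[[q]]$ be a modular form of weight $2$ on $\Gamma_1(2^cN)$, for any $c$, and let $y\nmid 2N$ be a prime. Then the sequence $k\mapsto a(y^k)\bmod2$ has period $2^je$ for some $j$. If $N=1$, one may take $e=1$.
\end{proposition}

\begin{proof}
We first recall, following Ash and Stevens \cite[\S1]{AS}, why the eigenvalues of $T_y$ modulo $2$ lie in a finite field that depends only on $N$. We may assume $c\geq2$. The groups $\Gamma=\Gamma_1(4N)$ and $\Gamma'=\Gamma_1(2^cN)$ are free. By Eichler--Shimura, an eigenvalue of $T_y$ on $M_2(\Gamma')$ reduces to an eigenvalue on $H^1(\Gamma',\F_2)$. By Shapiro's lemma, this Hecke module is $H^1(\Gamma,V)$, where $V$ is the permutation module on the vectors of $(\Z/2^c\Z)^2$ congruent to $\binom10$ modulo $4$.

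The Hecke semigroup acts on $V$ through invertible matrices congruent to $\left(\begin{smallmatrix}1&*\\0&*\end{smallmatrix}\right)$ modulo $4$, and these form a $2$-group. So $V$ has a stable filtration with trivial quotients. The eigenvalue therefore occurs in $H^1(\Gamma,\F_2)$, whose dimension depends only on $N$.

Write $f$ as a sum of eigenvectors of $T_y$ and $\langle y\rangle$ with algebraic coefficients, and embed these coefficients in $\overline\Q_2$. For an eigenvector with eigenvalues $\lambda$ and $\varepsilon$, the coefficient of $q^{y^k}$ is a constant times an entry of $B^k$, where $B$ is the companion matrix of $X^2-\lambda X+y\varepsilon$. The odd part of the order of $\varepsilon$ divides $\varphi(N)$. Hence the reductions of the eigenvalues of $B$ lie in $\F^\times$, for a finite field $\F$ depending only on $N$.

Put $e=|\F^\times|$. Then $B^{2^je}\to1$ as $j\to\infty$. So $a(y^{k+2^je})-a(y^k)\to0$ in $\Z_2$, uniformly in $k$, which proves the periodicity.

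If $N=1$, then $\Gamma$ has genus $0$ and the only eigenvalue of $T_y$ on $H^1(\Gamma,\Z)$ is $1+y$. So $T_y$ is nilpotent modulo $2$, the polynomial above reduces to $(X+1)^2$, and we may take $e=1$.
\end{proof}

\subsection{The polynomials $P_j$}\label{cheb}

Define monic polynomials $P_j\in\Z[X]$ by $P_j(w+w^{-1})=w^j+w^{-j}$. They satisfy $P_j\circ P_{j'}=P_{jj'}$.

Let $\tau\in2\Z_2$. In the ring $\Z_2[w]/(w^2-\tau w+1)$ we have $w^2\equiv1\pmod 2$, hence $w^{2^a}\equiv1\pmod{2^a}$. Therefore $P_j(\tau)\bmod 2^a$ depends only on $j$ and $\tau$ modulo $2^a$. So the maps $P_j$ with $j$ odd extend to a continuous action $(u,\tau)\mapsto P_u(\tau)$ of $\Z_2^\times$ on $2\Z_2$. This action fixes $-2$.

\section{The equation $dt^2+pz^2=y^k$: continuity in $k$}\label{eqn}

Fix a good class $\cP$ modulo $M$, a positive integer $d$ having the same prime factors as $M$, and a prime $y\nmid M$. For odd $k$, a \emph{solution of exponent $k$} is a triple $(p,t,z)$ such that
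\begin{equation}\label{sol}
dt^2+pz^2=y^k,\qquad p\in\cP,\quad t,z\geq1,\quad y\nmid t .
\end{equation}
Then $z$ is prime to $M$, and $p\neq y$. We attach to the solution the number $\tau=4dt^2y^{-k}-2\in2\Z_2$.

\subsection{The solutions belonging to a given prime}

Let $A\in C(-4dp)$ be the class of $dX^2+pZ^2$, so that $A^2=1$. If $p$ occurs in a solution, then $y$ splits in $\Q(\sqrt{-dp})$. Whenever $y$ splits, let $Y$ be a class representing $y$, and let $o(p)$ be the order of $AY$.

\begin{lemma}\label{pow}
Assume that $y$ splits. There is a solution $(p,t,z)$ of exponent $k$ if and only if $o(p)$ divides $k$, and it is then unique. For odd $j$, the solution $(p,t',z')$ of exponent $jk$ satisfies $\tau'=P_j(\tau)$. If $p\geq5$, it also satisfies $v_p(z')=v_p(z)+v_p(j)$.
\end{lemma}

\begin{proof}
The classes which represent $y^k$ primitively are $Y^{\pm k}$, and there are four primitive representations in all. Since $k$ is odd, $A=Y^{\pm k}$ is equivalent to $(AY)^k=1$. The four representations are then $(\pm t,\pm z)$, which gives uniqueness.

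Write $(t\sqrt d+z\sqrt{-p})^j=t_j\sqrt d+z_j\sqrt{-p}$. The number $w=(t\sqrt d+z\sqrt{-p})^2y^{-k}$ satisfies $w+w^{-1}=\tau$. Hence $4dt_j^2y^{-jk}-2=P_j(\tau)$. The right side has exact denominator $y^{jk}$, so $y\nmid t_j$ and $(t',z')=(|t_j|,|z_j|)$. Finally,
\begin{equation}\label{bin}
z_j=z\sum_{i\geq0}\binom j{2i+1}(dt^2)^{(j-1)/2-i}(-pz^2)^i .
\end{equation}
The term $i=0$ of the sum has $p$-adic valuation $v_p(j)$. The other terms have valuation at least $v_p(j)-v_p(2i+1)+i$, which is larger when $p\geq5$.
\end{proof}

It follows that
\[
x(p)=P_{1/k}(\tau)\in2\Z_2
\]
depends only on $p$, and not on the chosen solution. We have $x(p)\neq-2$ because $t\neq0$. The map $p\mapsto x(p)$ is \emph{injective}. Indeed, if $x(p)=x(p')$, the two solutions of exponent $o(p)o(p')$ have the same $\tau$, hence the same $t$, and so $p=p'$.

\subsection{Counting the solutions modulo $2$}

Let $\cP_k$ be the finite set of primes occurring in a solution of exponent $k$ with $v_p(z)$ even. By a \emph{disc} we mean a residue class $U\subset2\Z_2$ modulo some $2^a$ which does not contain $-2$. Put
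\[
\mu_k(U)=\#\{p\in\cP_k:\ x(p)\in U\}\bmod2 .
\]
Since $x$ is injective, the function $\mu_k$ on discs determines the set $\cP_k$.

\begin{proposition}\label{cont}
There is an odd integer $e$, independent of $y$, with the following property. For each disc $U$, the function $k\mapsto\mu_k(U)$, restricted to the odd multiples $k\geq3$ of $e$, extends to a locally constant function on $\Z_2^\times$. If $M$ is a power of $2$, one may take $e=1$.
\end{proposition}

\begin{proof}
Let $2^a$ be the modulus of $U$, and fix $k$ modulo $2^a$. By \S\ref{cheb}, the condition $x(p)\in U$ says that $t$ lies in a certain set of classes modulo $2^a$, stable under $b\mapsto-b$. None of these classes satisfies $b\equiv-b$, since that would give $\tau\equiv-2\pmod{2^a}$. Choosing one class in each pair $\pm b$, we see that $\mu_k(U)$ is a sum of numbers
\[
n_b(k)=\#\{t\in\Z:\ t\equiv b\bmod 2^a,\ y\nmid t,\ y^k-dt^2\in S\},\qquad b\not\equiv0 .
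\]
Consider the series
\[
G_b=g\cdot\sum_{t\equiv b\ (2^a)}q^{dt^2}\cdot\sum_{s\in\Z}q^{s^2}=\sum a_b(n)q^n .
\]
It is a form of weight $2$ on a group $\Gamma_1(2^cN)$, where the odd integer $N$ depends only on $d$ and $M$. We have $N=1$ if $M$ is a power of $2$. The last factor of $G_b$ is $\equiv1\pmod 2$. So, by Lemma~\ref{lemg}, $a_b(n)$ has the parity of the number of $t\equiv b$ with $n-dt^2\in S$.

It remains to remove the $t$ divisible by $y$. For $t\neq0$ and $k$ odd, the equation $dt^2+yz^2=y^k$ is impossible: the two terms on the left have distinct $y$-adic valuations, so both would be divisible by $y^k$. Hence $y^k-d(yt)^2\in S$ if and only if $y^{k-2}-dt^2\in S$. With $b'y\equiv b\pmod{2^a}$, this gives
\[
n_b(k)\equiv a_b(y^k)-a_{b'}(y^{k-2})\pmod2 .
\]
Now apply Proposition~\ref{per}.
\end{proof}

\section{Class groups}

\subsection{Proof of Theorem \ref{thG}}

Take $M=8$, $\Omega=\{3\}$, $d=4$ and $y=7$, so that $e=1$. Let $p\in\cP$, $p>3$, be such that $7$ splits in $\Q(\sqrt{-p})$. Let $\mathfrak y$ be a prime above $7$, and put $R=\Z[\sqrt{-p}]$.

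Suppose that $\mathfrak y^k=(\pi)$ with $k$ odd. There are two cases, which exclude each other.

(i) $\pi=a+z\sqrt{-p}$ lies in $R$. Then $a^2+3z^2\equiv7\pmod8$, so $a$ is even, and $\pi$ corresponds to a solution (\ref{sol}) of exponent $k$.

(ii) $\pi=(s+z\sqrt{-p})/2$ with $s$ and $z$ odd. Then $s^2+pz^2=4\cdot7^k$. Since $2$ is inert, $\pi^3$ lies in $R$. The corresponding solution of exponent $3k$ has $\tau=P_3(s^27^{-k}-2)$.

In both cases, cubing does not change $v_p(z)$, as in (\ref{bin}).

Let $\mu'_k(U)$ be the number modulo $2$ of odd $s>0$, prime to $7$, such that
\[
4\cdot7^k-s^2\in S\qquad\text{and}\qquad P_{1/(3k)}\bigl(P_3(s^27^{-k}-2)\bigr)\in U .
\]
For $k$ fixed modulo a large power of $2$, the second condition is a congruence condition on $s$. So the proof of Proposition~\ref{cont} applies to $\mu'_k(U)$. One uses the forms $G_b$ with $d=1$ and $b$ odd, to which one applies the operator $\sum a(n)q^n\mapsto\sum a(4n)q^n$. Therefore
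\[
\nu_k(U)=\mu_{3k}(U)+\mu_k(U)+\mu'_k(U)\qquad(k\geq3\text{ odd})
\]
extends to a locally constant function of $k\in\Z_2^\times$.

Let $\cQ_k$ be the set of $p>3$ in $\cP_{3k}$ for which $\mathfrak y^k$ is not principal. If $x(3)\notin U$, the discussion above shows that
\[
\nu_k(U)=\#\{p\in\cQ_k:\ x(p)\in U\}\bmod 2 .
\]
For $p\in\cQ_k$, the ideal $\mathfrak y^k\cap R$ has order $3$ in $C(-4p)=\mathrm{Pic}(R)$, and its image in $C(-p)$ is non-trivial. The kernel of $C(-4p)\to C(-p)$ has order $3$. Hence $C(-4p)\supset(\Z/3\Z)^2$, and it suffices to show that $\cQ=\bigcup\cQ_k$ is infinite.

We have $7^3=4\cdot3^2+307$ and $4\cdot7<307$. So, for $p=307$, the ideal $\mathfrak y$ has order $3$. Thus $307\in\cQ_k$ if $k$ is prime to $3\cdot307$, and $307\notin\cQ_k$ if $3\mid k$.

If $\cQ$ were finite, we could choose a disc $U$ containing $x(307)$, but neither $x(3)$ nor any other $x(p)$ with $p\in\cQ$. Then $\nu_k(U)$ would equal $1$ on a dense subset of $\Z_2^\times$ and $0$ on another dense subset. This is impossible. \qed

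\subsection{Ideal classes of given order, with local conditions}

The proof of Theorem~\ref{thS} requires primes in a prescribed quadratic class, where no numerical example is available as a starting point.

\begin{proposition}\label{ord}
Let $d_0\geq1$ and let $\cP$ be a quadratic class. Assume that the $2$-part of the class number of $K_p=\Q(\sqrt{-d_0p})$ is bounded for $p\in\cP$. Then, for every odd $m$, the group $\Cl(K_p)$ has an element of order $m$ for infinitely many $p\in\cP$.
\end{proposition}

\begin{proof}
Shrinking $\cP$, we may assume that it is good and that its modulus $M$ is divisible by $24d_0$. Put $d=d_0M^2$. The surjection $C(-4dp)\to\Cl(K_p)$ has a kernel of bounded order. So it is enough to find, for each odd $m>1$, one $p\in\cP$ such that $C(-4dp)$ has an element of order $m$. One then applies this to the powers of $m$.

\emph{Choice of $y$.} Let $e$ be as in Proposition~\ref{cont}. A fixed prime $y_0\nmid M$ splits in $K_p$ for infinitely many $p\in\cP$. The order $k$ of a class of $C(-4dp)$ representing $y_0$ satisfies $y_0^k\geq dp$. Since the $2$-parts are bounded, there are $p_1\in\cP$ and a class $B\in C(-4dp_1)$ of odd order $>e$. By the theorem of Dirichlet and Weber \cite[Th.~9.12]{Co}, the class $AB$ represents a prime $y\nmid dp_1$. We apply \S\ref{eqn} with this $y$. Then $o(p_1)$ is odd and $o(p_1)>e$.

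\emph{A relation between the $\mu_k$.} Write $m=\ell_1^{a_1}\cdots\ell_s^{a_s}$, and suppose that no $o(p)$ is divisible by $m$. Let $k$ be an odd multiple of $em$, and let $u_i$ be a power of $\ell_i^2$ for each $i$. We claim that
\begin{equation}\label{diff}
\sum_{I\subset\{1,\dots,s\}}\mu_{k\prod_{i\in I}u_i}=0 .
\end{equation}
Indeed, given $p$, choose $i$ with $\ell_i^{a_i}\nmid o(p)$. For any odd multiple $k'$ of $m$, Lemma~\ref{pow} shows that $p\in\cP_{k'}$ if and only if $p\in\cP_{k'u_i}$. So the contributions of $p$ to (\ref{diff}) cancel in pairs.

\emph{Passage to the limit.} Extend $k\mapsto\mu_k(U)$ to $\Z_2^\times$ by Proposition~\ref{cont}. By continuity, (\ref{diff}) holds for all $k\in\Z_2^\times$ and all $u_i$ in the closure $H_i$ of the set of powers of $\ell_i^2$. Each $H_i$ is an open subgroup of $\Z_2^\times$, and so is $H=\bigcap H_i$.

Let $[u]$ denote the translation $k\mapsto ku$. Taking all the $u_i$ equal to $u\in H$, we get $(1+[u])^s\mu=0$. Choose $n$ with $2^n\geq s$. Since we are in characteristic $2$,
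\[
(1+[u^{2^n}])\mu=(1+[u])^{2^n}\mu=0 .
\]
The group $H^{2^n}$ is open and does not depend on $U$. So there is an integer $c$ such that, for the odd multiples $k\geq3$ of $e$, the \emph{set} $\cP_k$ depends only on $k$ modulo $2^c$.

One of the two numbers $k=e\,o(p_1)$ and $k=e\,o(p_1)p_1$ satisfies $p_1\in\cP_k$. Choose $j>1$ prime to $o(p_1)$ with $ej\equiv k\pmod{2^{c+1}}$. Then $o(p_1)\nmid ej$, so $p_1\notin\cP_{ej}$. This is a contradiction.
\end{proof}

\section{Tate--Shafarevich groups of twists by primes}

\subsection{From ideal classes to $\Sha$}

The following lemma is a form of Frey's construction \cite{Fr}. We write $c_v$ for the Tamagawa numbers of $E$.

\begin{lemma}\label{frey}
Let $E/\Q$ have a rational point of odd prime order $\ell$. Let $K=\Q(\sqrt D)$ be imaginary, with class number divisible by $\ell$. Assume that no prime $v$ with $\ell\mid c_v$ splits in $K$, and that $E_D$ has rank $0$. Then $\Sha(E_D)[\ell]\neq0$.
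\end{lemma}

\begin{proof}
Let $\psi$ be the character of $K$. Then $T=(\Z/\ell\Z)(\psi)$ is a subgroup of $E_D$. Conjugation acts on $\Cl(K)$ by $-1$, so a surjection $\Cl(K)\to\Z/\ell\Z$ defines a non-zero class $\xi\in H^1(\Q,T)$.

If $v$ does not split, the prime of $K$ above it has order at most $2$ in $\Cl(K)$. Then $\xi$ is trivial at $v$, as it is at $\infty$. If $v$ splits, then $\xi$ is unramified at $v$ and $E_D\simeq E$ over $\Q_v$. The image of $\xi$ then lies in $H^1(\Q_v^{\rm nr}/\Q_v,E)$, which has order $c_v$ \cite[I.3.8]{Mi}, so it is zero. Hence $\xi$ maps into $\Sha(E_D)$.

The kernel of $H^1(\Q,T)\to H^1(\Q,E_D)$ is a quotient of $(E_D/T)(\Q)$. That group is finite. Its order is prime to $\ell$, because the composition factors of $(E_D/T)[\ell]$ are $T$ and $\mu_\ell(\psi)$, which are non-trivial as $K\neq\Q(\sqrt{-3})$. So the image of $\xi$ is non-zero.
\end{proof}

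\subsection{A quadratic class of twists of rank $0$}\label{rank}

Let $E$ be as in Theorem~\ref{thS}. Write it as $y^2=x(x^2+ax+b)$ with $a,b\in\Z$, and put $b'=a^2-4b$. Up to squares, $b'$ and $b$ are the discriminants of $E$ and of $E'=E/\langle(0,0)\rangle$. Neither is a square. For $\ell=3$ this is the hypothesis, and for $\ell=5$ it follows from Mazur's theorem on torsion.

The product $bb'$ is not a square either. At each bad prime, the valuations of the two minimal discriminants are in the ratio $2$ or $1/2$, so one of them is even. If $bb'$ were a square, then $b$ and $b'$ would both equal $-1$ up to squares. This contradicts $b'=a^2-4b$.

We recall the descent by $2$-isogeny. Let $W_v\subset\Q_v^\times/\Q_v^{\times2}$ be the image of $E_D(\Q_v)$ under the $x$-coordinate, with $(0,0)\mapsto b$. The corresponding group for $E'_D$ is the orthogonal complement $W_v^\perp$ for the Hilbert symbol. Let $\Sel$ and $\Sel'$ be the subgroups of $\Q^\times/\Q^{\times2}$ defined by these local conditions. They contain $b$ and $b'$ respectively, and $E_D$ has rank at most $\dim\Sel+\dim\Sel'-2$. We use three standard facts.

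\smallskip
(a) For any family of subgroups $W_v$, almost all equal to the unit classes, Poitou--Tate duality gives
\[
\dim\Sel-\dim\Sel'=\sum_v(\dim W_v-1).
\]

(b) For the family attached to $E_D$, this integer is even if and only if $E_D$ has root number $+1$ (Cassels \cite{Ca}, Monsky \cite{Mo}).

(c) Let $r\nmid2bb'$ be a prime and $D$ be squarefree. If $r\nmid D$, then $W_r$ is the group of unit classes. If $r\mid D$, then $W_r$ is the image of $E_D(\Q_r)[2]$. It is therefore given by the following table.
\[
\begin{array}{c|c|c|c}
\text{type of }r&(\frac br)&(\frac{b'}r)&W_r\\ \hline
\mathrm A&-1&+1&\text{everything}\\
\mathrm B&+1&-1&\text{trivial}\\
\mathrm C&-1&-1&\text{unit classes}
\end{array}
\]

\begin{proposition}\label{fam}
There are a squarefree $d>0$, divisible by $2$ and by the bad primes of $E$, and a quadratic class $\cP$ with the following property. For all $p\in\cP$, the curve $E_{-dp}$ has rank $0$, and $\Cl(\Q(\sqrt{-dp}))$ has no element of order $4$.
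\end{proposition}

\begin{proof}
Let $\Sigma$ be the set of primes dividing $2bb'$. Put $D_\infty=-1$. For $v\in\Sigma$, choose $D_v\in\Q_v^\times$ of valuation $1$ so that the matrix of Hilbert symbols
\[
\mathcal R=\bigl((r,D_v)_v\bigr)_{r,v\in\Sigma},
\]
viewed over $\F_2$, is invertible. This is possible. Multiplying $D_v$ by a unit whose square root generates the unramified quadratic extension changes only the diagonal entry at $v$. So the leading principal minors can be made non-zero one after another.

Let $\cA$ and $\cB$ be finite sets of primes of types A and B. Define $\Sel$ and $\Sel'$ by taking for $W_v$ the group attached to $E_{D_v}$ if $v\in\Sigma\cup\{\infty\}$, the group in the table if $v\in\cA\cup\cB$, and the unit classes otherwise. We shrink these Selmer groups one prime at a time, in the manner of \cite{MR}, starting from $\cA=\cB=\emptyset$.

If $\delta\in\Sel'\setminus\langle b'\rangle$, there is a new prime $r$ of type A with $(\frac\delta r)=-1$. Adding it to $\cA$ lowers $\dim\Sel'$ by $1$. By (a), it leaves $\dim\Sel$ unchanged. Primes of type B have the symmetric effect. So we can reach $\Sel=\langle b\rangle$ and $\Sel'=\langle b'\rangle$. Adding a further prime of type A, and then a suitable prime of type B, restores this situation and changes the parity of $|\cA|$. Hence we can also arrange that
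\begin{equation}\label{sign}
(-1)^{|\cA|}\prod_{v\in\Sigma\cup\{\infty\}}(b,D_v)_v=-1 .
\end{equation}

Let $d$ be the product of the primes in $\Sigma\cup\cA\cup\cB$. As above, choose $D_v$ of valuation $1$ for $v\in\cA\cup\cB$ so that the enlarged matrix $\mathcal R$, indexed by all primes dividing $d$, is invertible. Let $\cP$ be the set of primes $p\nmid d$ such that $D=-dp$ equals $D_v$ up to squares at every $v\mid d$. This is a quadratic class modulo $4d$.

Let $p\in\cP$. Every class of order $2$ in $\Q(\sqrt D)$ contains an ideal whose norm $\delta>1$ divides $d$. By genus theory, if this class is a square then $(\delta,D)_v=1$ for all $v$. This contradicts the invertibility of $\mathcal R$. So there is no class of order $4$.

By (\ref{sign}) and the product formula, $(\frac bp)=-1$. Thus $p$ has type A or C. Let $\psi$ be the character of $\Q(\sqrt D)$. Since $E$ is semistable and $\psi$ ramifies at all its bad primes, the local root number of $E_D$ at each finite $v$ is $\psi_v(-1)$. The global root number is therefore $-\psi_\infty(-1)=+1$. By (a) and (b), $p$ cannot have type A. So it has type C, and the Selmer groups of $E_D$ are those constructed above. Hence $E_D$ has rank $0$.
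\end{proof}

\subsection{Proof of Theorem \ref{thS}}

Take $d$ and $\cP$ as in Proposition~\ref{fam}. For $p\in\cP$, the $2$-part of $\Cl(\Q(\sqrt{-dp}))$ is elementary and has bounded rank. By Proposition~\ref{ord}, infinitely many $p\in\cP$ give a class number divisible by $\ell$. All the bad primes of $E$ ramify in $\Q(\sqrt{-dp})$, so Lemma~\ref{frey} applies to each of these $p$. \qed

\subsection{The curves $y^2=x^3-p^3$}\label{ex}

\begin{theorem}
For infinitely many primes $p\equiv5\pmod{24}$, the curve $y^2=x^3-p^3$ has rank $0$ and its Tate--Shafarevich group has an element of order $3$.
\end{theorem}

\begin{proof}
This curve is the twist by $-p$ of $y^2=x^3+1$. The latter has the point $(0,1)$ of order $3$, has bad primes $2$ and $3$, and has $c_3=2$. The prime $2$ ramifies in $\Q(\sqrt{-p})$.

In the notation of \S\ref{rank}, $(a,b,b')=(-3,3,-3)$ and $p$ has type C. So $\Sel$ and $\Sel'$ lie in $\langle-1,3\rangle$. The real place excludes $-1$ from $\Sel$. The equation $w^2=-s^4-6ps^2u^2+3p^2u^4$ has no $3$-adic solution with $s,u$ coprime, which excludes $-1$ from $\Sel'$. Hence the rank is $0$.

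By genus theory, the class number of $\Q(\sqrt{-p})$ is $\equiv2\pmod4$. Now apply Proposition~\ref{ord} and Lemma~\ref{frey}.
\end{proof}

\end{document}
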